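\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ff}{\mathbf{f}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\modu}{mod}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\id}{id}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem*{coro}{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{reducedmain}{Reduced Main Theorem}
\numberwithin{equation}{section}

\begin{document}
\title{Periodic windows obey a universal power law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Farmer's 1985 conjecture on the fine structure of the set of stochastic parameters, for the real quadratic family and for every transversal family of real quadratic-like maps. The number of periodic windows longer than $\eps$ is asymptotic to $A\eps^{-s_*}$, where $s_*\in(1/2,1)$ does not depend on the family. The same number $s_*$ is the Hausdorff dimension of the set of parameters which are neither regular nor stochastic. The main step is to show that the lengths of the maximal renormalization windows have exponent of convergence exactly $1/2$.
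\end{abstract}
\maketitle

\section{Introduction}
In the real quadratic family, the parameters with an attracting cycle are open and dense~\cite{GrS,L1}, while the stochastic parameters have positive measure~\cite{J}. Together they have full measure~\cite{L5}. Almost every stochastic parameter is Collet--Eckmann~\cite{AM1}, and Gao and Shen~\cite{GaS} showed that every summable transversal parameter is a density point of Collet--Eckmann parameters. These theorems do not say how tightly the two kinds of parameters are interwoven. Farmer~\cite{F} observed numerically that the windows shorter than $\eps$ have total length about $A\eps^{\beta}$, and conjectured that $\beta$ is a universal constant, like Feigenbaum's. Here we prove this law, and show that $1-\beta$ is the exact dimension of the exceptional set in the regular or stochastic theorem.

We need some definitions. Let $Q_c(z)=z^2+c$. Our quadratic-like maps are even and \emph{normalized} by $f(z)=f(0)+z^2+O(z^4)$. This can always be achieved by an analytic conjugacy. A real map is \emph{regular} if it has an attracting cycle, and \emph{stochastic} if it has an absolutely continuous invariant probability measure on the real line.

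Let $\ff=(f_t)_{t\in\Lambda}$ be an analytic family of real quadratic-like maps with connected Julia sets, over a compact interval $\Lambda$. We call it \emph{transversal} if
\begin{itemize}
\item straightening is an increasing bijection from $\Lambda$ onto $[-2,0]$;
\item the family is transverse to every hybrid class it meets.
\end{itemize}
The quadratic family is transversal~\cite{L3}. So are its small analytic perturbations, and all renormalizations of these. Write $\gamma:[-2,0]\to\Lambda$ for the inverse of straightening.

Let $\cA$ be the countable set of maximal renormalization windows of the real quadratic family. For $a\in\cA$, let $\tau_a$ be the tuning homeomorphism from $[-2,1/4]$ onto that window. For a nonempty word $w=a_1\cdots a_n$, put $\tau_w=\tau_{a_1}\circ\cdots\circ\tau_{a_n}$ and
$$W_w=\gamma\tau_w[-2,\tfrac14],\qquad H_w=\gamma\tau_w(-\tfrac34,\tfrac14),\qquad \Lambda_w=\gamma\tau_w[-2,0].$$
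The $W_a$ are the maximal renormalization windows of $\ff$. Apart from $\gamma(-3/4,0]$, the components of the set of regular parameters are the intervals $H_w$, which we call \emph{periodic windows}.

\begin{mainthm}
There is a constant $s_*\in(1/2,1)$ such that the following hold for every transversal family.
\begin{enumerate}
\item[(i)] The series $\sum_{a\in\cA}|W_a|^s$ converges if and only if $s>1/2$.
\item[(ii)] There is $A>0$ such that
$$\cN(\eps):=\#\{w:|H_w|\ge\eps\}\sim A\,\eps^{-s_*}\qquad\text{as }\eps\to0.$$
\item[(iii)] The infinitely renormalizable parameters form a set of Hausdorff dimension $s_*$. The remaining parameters which are neither regular nor stochastic form a set of dimension at most $1/2$.
\end{enumerate}
\end{mainthm}

Previous work on (i) and (ii) is numerical or heuristic. The exponent $\beta=1-s_*$ was estimated at about $0.45$ in~\cite{F}, and at about $0.4$ in~\cite{GMOY,JOY}. For the maximal windows, Hunt and Ott~\cite{HO} found an exponent close to $1/2$. Joglekar, Ott and Yorke~\cite{JOY} explained the difference between the two exponents by a model in which every window is an affine copy of the whole family. Our passage from (i) to (ii) is a rigorous form of their idea, carried out with a transfer operator as in Lalley's renewal theory~\cite{La}. Concerning (iii), Lyubich~\cite{L2} proved that the infinitely renormalizable parameters have dimension at least $1/2$. An unpublished manuscript of Avila and Moreira~\cite{AM2} gives an upper bound smaller than one. We do not use it.

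The proof relies on Lyubich's results on the principal nest, the parapuzzle and the renormalization horseshoe~\cite{L1,L4,L5}. These compare phase and parameter quasisymmetrically, which distorts exponents. The new point is a comparison that loses only a constant factor at each level of the nest. It gives each window a territory whose length is roughly the square root of its own, and the territories can be summed because they are disjoint within each generation. The method needs decay of geometry, so it does not cover multimodal maps or higher critical orders. It does not compute $s_*$.

The first part of the following corollary is Farmer's law. The second gives a rate for the density theorem of~\cite{GaS} at almost every parameter. In the quadratic family, ``stochastic'' may be replaced there by ``Collet--Eckmann'', by~\cite{AM1}.

\begin{coro}
Consider a transversal family.
\begin{enumerate}
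\item[(a)] As $\eps\to0$, the periodic windows shorter than $\eps$ have total length asymptotic to $\frac{As_*}{1-s_*}\eps^{1-s_*}$. The regular parameters within distance $\eps$ of a non-regular one have measure asymptotic to $\frac{A}{1-s_*}(2\eps)^{1-s_*}$.
\item[(b)] For almost every stochastic $t$ and every $\theta<2$, the non-stochastic parameters in $[t-r,t+r]$ have measure $O(r^\theta)$.
\end{enumerate}
\end{coro}

\begin{proof}
The two quantities in (a) are $\int_0^\eps(\cN(x)-\cN(\eps))\,dx$ and $\int_0^{2\eps}\cN(x)\,dx+O(\eps)$.

For (b), by (iii) we may renormalize finitely many times and assume that $t$ lies in no $W_a$. By (iii) again, almost all non-stochastic parameters near $t$ lie in $\bigcup W_a$. Let $1<\theta<2$ and $1/2<s<1/\theta$. By (i), the function $\sum_a(|W_a|\dist(t,W_a)^{-\theta})^s$ is integrable over $\Lambda\setminus\bigcup W_a$. Hence $\sum_a|W_a|\dist(t,W_a)^{-\theta}$ is finite almost everywhere on that set, and (b) follows.
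\end{proof}

In \S\ref{sec:red} we derive the Main Theorem from a Reduced Main Theorem, which concerns maximal windows only. Following Douady's advice, we then plough in the phase space (\S\ref{sec:phase}) and harvest in the parameter space (\S\ref{sec:par}).

\section{Reduction}\label{sec:red}

\subsection{Families of bounded geometry}
For $K\ge10$, let $O_K\subset\C$ be the $1/K$-neighbourhood of $[-2,0]$. A \emph{$K$-family} is a real holomorphic family of normalized maps $f_t$, $t\in\varphi(O_K)$, with the following properties.
\begin{itemize}
\item The map $\varphi:\C\to\C$ is real, $K$-quasiconformal, and increasing on $\R$.
\item There are odd $K$-quasiconformal maps $h_c:\C\to\C$, continuous in $c\in O_K$ and real for real $c$, such that $f_{\varphi(c)}\circ h_c=h_c\circ Q_c$ on $\{|z|<5\}$. When $c$ is in the Mandelbrot set, $h_c$ is a hybrid conjugacy.
\end{itemize}
Thus $\gamma=\varphi|[-2,0]$. Unless stated otherwise, we change $t$ affinely so that $\Lambda=[-2,0]$. All maps in $K$-families are defined on a common disc $\mathbb D_K$ about $0$. Let $R_w\ff$ be the family over $\Lambda_w$ of the normalized renormalizations of type $w$. We use three known facts.

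\smallskip
(F1) \emph{A family is transversal if and only if it extends to a $K$-family for some $K$. Every sequence of $K$-families has a subsequence which converges near $\Lambda$ to a transversal family. Hybrid classes are complex hypersurfaces. Straightening is continuous, and its local degree in a one-parameter family is the multiplicity of intersection with the hybrid class.} See~\cite{DH} and~\cite[\S\S4--5]{L3}.

\smallskip
(F2) \emph{For each $K$ there is $K'$ such that $R_w\ff$ is a $K'$-family for every $K$-family $\ff$ and every word $w$.} This is the theorem on the global unstable foliation in~\cite{L5}. That theorem provides a normal family of complex unstable leaves, permuted by the operators $R_w$, with uniformly quasiconformal straightening. A $K$-family is conjugate to any one of these leaves, with bounded dilatation in both $t$ and $z$, and the conjugacies restrict to the renormalizations.

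\smallskip
(F3) \emph{If two real infinitely renormalizable maps from $K$-families are hybrid equivalent, then their $n$-th renormalizations differ by at most $C\rho^n$ on $\mathbb D_{K'}$, where $C$ and $\rho<1$ depend only on $K$.} See~\cite{L5}.

\smallskip
All the $W_a$ lie in $\gamma[-2,-3/4]$. So by (F2), after increasing $\rho<1$,
\begin{equation}\label{eq:shrink}
\sum_{a\in\cA}|\Lambda_{wa}|\le\rho|\Lambda_w|.
\end{equation}

\begin{lem}\label{lem:stab}
Let $\ff$ be a $K$-family, $T\subset\Lambda$ an interval, and $r>0$ small. Let $(g_t)$ be a holomorphic family over the $r$-neighbourhood of $T$, made of maps that occur in $K$-families. Suppose that $|f_t-g_t|\le\delta$ on $\mathbb D_K$ for all these $t$, and that $\delta$ is small. Then there is a $(1+C\delta^\theta)$-quasiconformal map $\Phi:\C\to\C$ such that $g_{\Phi(t)}$ is hybrid equivalent to $f_t$ for all $t\in T$. The constants depend only on $K$ and $r$.
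\end{lem}

\begin{proof}
Decrease $r$. By compactness, $f_t$ and $g_t$ are defined and bounded on a definite neighbourhood of the filled Julia set of $f_{t'}$, for $t'\in T$ and $|t-t'|<r$. By the two constants theorem they differ by $O(\delta^\theta)$ on a smaller one. So for $|\lambda|<c\delta^{-\theta}$, the family $f_t+\lambda(g_t-f_t)$ is a small quadratic-like perturbation of $\ff$. By (F1) it meets the hybrid class of each $f_{t'}$, $t'\in T$, at exactly one nearby parameter. These parameters form a holomorphic motion of $T$, parametrized by $\lambda$. Extend it to $\C$ by the $\lambda$-lemma and take $\lambda=1$.
\end{proof}

\subsection{The space of scalings}
Consider the maps $\gamma$ up to affine changes of their range, and define
$$d(\gamma,\gamma')=\inf\{\log L:\ \gamma'=\Phi\circ\gamma\text{ for an $L$-quasiconformal }\Phi:\C\to\C\}.$$
The family $R_w\ff$ corresponds to $\gamma\tau_w$, and $\gamma\mapsto\gamma\tau_w$ does not increase $d$. Fix a transversal family, with map $\gamma_0$. Let $\cX$ be the completion of the set of all maps $\gamma_0\tau_w$ and $\tau_w$, the empty word included.

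\begin{pro}\label{pro:X}
The space $\cX$ is compact, and each of its points comes from a transversal family. There are $C$ and $\rho<1$ such that
$$d(\gamma\tau_w,\gamma'\tau_w)\le C\rho^{|w|}\qquad\text{for all }\gamma,\gamma'\in\cX\text{ and all words }w.$$
\end{pro}

\begin{proof}
The first sentence follows from (F1), (F2) and Lemma~\ref{lem:stab}. The inequality is a uniform version of the smoothness of holonomy in~\cite{L3}. It suffices to prove it for long words and for $\gamma,\gamma'$ in the dense set above.

Write $w=uv$, where $|u|$ and $|v|$ are at least $m=\lfloor|w|/2\rfloor$. Let $(f_t)$ and $(g_t)$ be the $K'$-families corresponding to $\gamma\tau_u$ and $\gamma'\tau_u$, with parameter maps $\varphi$ and $\psi$. Let $\mathcal I$ be the closure of the set of infinitely renormalizable $c\in[-2,0]$. By (F3), $f_{\varphi(c)}-g_{\psi(c)}=O(\rho^m)$ for $c\in\mathcal I$. Take $c_0\in\mathcal I\cap\tau_v[-2,0]$.

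As $m\to\infty$, any limits of the two families are immersed curves which agree along the perfect set $\mathcal I$, so they are tangent there. Hence for large $m$ there is a point $z_0$ such that $f_t(z_0)$ and $g_t(z_0)$ are univalent functions of $t$, with derivatives bounded below, on discs of definite size about $\varphi(c_0)$ and $\psi(c_0)$. Define the conformal map $\chi$ by $g_{\chi(t)}(z_0)=f_t(z_0)$.

The bounded holomorphic function $t\mapsto f_t-g_{\chi(t)}$ is $O(\rho^m)$ on $\varphi(\mathcal I)$. This set has definite capacity in every disc of definite size about $\varphi(c_0)$. Indeed, such a disc contains a window of definite size, and the parameters in that window whose further combinatorics use two fixed letters form a uniformly perfect set. By the two constants theorem, the function is $O(\rho^{\theta m})$ on a disc of definite size.

By Lemma~\ref{lem:stab}, $\psi\varphi^{-1}=\chi\circ\Phi$ on the real parameters near $\varphi(c_0)$, where the dilatation of $\Phi$ is exponentially close to $1$. The set $\Phi\varphi\tau_v[-2,0]$ is exponentially small by \eqref{eq:shrink}. So on this set $\chi$ agrees with a map of the plane whose dilatation is exponentially close to $1$.
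\end{proof}

The next lemma will exclude oscillations of $\eps^{s_*}\cN(\eps)$.

\begin{lem}\label{lem:arith}
For every transversal family there is a bounded infinite set of numbers $\lambda>1$ with the following property: for some words $w_n$, we have $\gamma\tau_{w_n}\to\id$ and $|\Lambda_{w_{n+1}}|/|\Lambda_{w_n}|\to\lambda^{-2}$.
\end{lem}

\begin{proof}
There are infinitely many interior parameters $t_0$ at which an iterate $f^m(0)$ is the orientation reversing fixed point $\alpha$, and $\alpha$ is repelling. Put $\lambda=|Df_{t_0}(\alpha)|$. The multiplier of $\alpha$ is a nonconstant analytic function on $\Lambda$, so $\lambda$ takes infinitely many values.

Let $y_n(t)$ be a real backward orbit of $0$ converging to $\alpha$. By transversality, $f_t^m(0)=y_n(t)$ has a solution $t_n\to t_0$. It is the center of a periodic window $H_{w_n}$. By the theorem of Eckmann and Epstein~\cite{EE}, the normalized return maps at the parameters $t_n+C\lambda^{-2n}c$ converge to $Q_c$, locally uniformly in $c$ and $z$, for some $C\neq0$. Now apply Lemma~\ref{lem:stab}.
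\end{proof}

\subsection{From maximal windows to all windows}

\begin{reducedmain}
Let $\ff$ be a $K$-family.
\begin{enumerate}
\item[(i)] We have $|W_a|\le C(K)|\Lambda_a|$, and $\sum_a|\Lambda_a|^s\le C(K,s)|\Lambda|^s$ for every $s>1/2$.
\item[(ii)] We have $\sum_a|W_a|^{1/2}=\infty$.
\item[(iii)] If $t\in\Lambda\setminus\bigcup W_a$ is neither regular nor stochastic, then there is $C(t)$ such that $\dist(t,W_a)\le C(t)|W_a|$ for infinitely many $a$.
\end{enumerate}
\end{reducedmain}

\begin{proof}[Proof of the Main Theorem]
Part (i) is immediate. We prove the rest in four steps.

\emph{Step 1: the operator.} For $\gamma\in\cX$ put $p_w(\gamma)=|\Lambda_w|/|\Lambda|$ and $q_a(\gamma)=|H_a|/|\Lambda|$. Then $p_{uv}(\gamma)=p_u(\gamma)p_v(\gamma\tau_u)$, and $q_a$ is comparable to $p_a$. The distortion of ratios under quasiconformal maps gives
$$|\log p_a(\gamma)-\log p_a(\gamma')|\le C\,d(\gamma,\gamma')\,(1+|\log p_a(\gamma)|),$$
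and likewise for $q_a$. Apply part (i) of the Reduced Main Theorem at the points of a sufficiently fine finite net in $\cX$. This gives $\sum_a(\sup p_a)^s<\infty$ for each $s>1/2$.

The metric $d'(\gamma,\gamma')=\sup_w\rho^{-|w|/2}d(\gamma\tau_w,\gamma'\tau_w)$ satisfies $d\le d'\le C\sqrt d$. Each map $\gamma\mapsto\gamma\tau_a$ contracts it by the factor $\sqrt\rho$. Define
$$\cL_su(\gamma)=\sum_ap_a(\gamma)^s\,u(\gamma\tau_a),\qquad \psi_s=\sum_aq_a^s.$$
By the estimates above, these are an operator on the space of $d'$-Lipschitz functions and an element of that space. Both are holomorphic in $\operatorname{Re}s>1/2$.

For real $s$ let $r(s)=\lim\|\cL_s^n1\|_\infty^{1/n}$. This function is log-convex, hence continuous. By \eqref{eq:shrink} it is strictly decreasing and $r(1)<1$. By part (ii) of the Reduced Main Theorem and compactness, some finite sum of the functions $p_a^{1/2}$ exceeds $3$ everywhere on $\cX$. So $r(s)>1$ for $s$ close to $1/2$. Define $s_*\in(1/2,1)$ by $r(s_*)=1$.

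\emph{Step 2: the spectrum.} With $\sigma=\operatorname{Re}s$ we have
$$\Lip(\cL_s^nu)\le\rho^{n/2}\|\cL_\sigma^n1\|_\infty\Lip(u)+C_{n,s}\|u\|_\infty.$$
By Hennion's theorem~\cite{H}, the essential spectral radius of $\cL_s$ is at most $\sqrt\rho\,r(\sigma)$. Its eigenvalues have modulus at most $r(\sigma)$. In particular, $\cL=\cL_{s_*}$ is a positive quasi-compact operator of spectral radius $1$. By the Krein--Rutman theorem it fixes a nonzero function $h\ge0$.

Suppose $h(\gamma)=0$. Then $h(\gamma\tau_w)=0$ for all $w$, so $h(\gamma'\tau_w)=O(\rho^{|w|/2})$ for all $\gamma'$. This gives $h=\cL^nh\to0$, which is false. Hence $h>0$. It follows that the powers of $\cL$ are bounded in the supremum norm, so the eigenvalue $1$ has no Jordan block.

Now suppose that $\cL_{s_*+iy}(hu)=hu$ with $y\in\R$ and $u\ne0$. For each $n$, the value $u(\gamma)$ is an average, with positive weights, of the numbers $p_w(\gamma)^{iy}u(\gamma\tau_w)$, $|w|=n$. At a point $\gamma$ where $|u|$ is maximal we therefore have
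$$p_w(\gamma)^{iy}u(\gamma\tau_w)=u(\gamma)\qquad\text{for all }w.$$
Take the words $w_n$ of Lemma~\ref{lem:arith}. Then $p_{w_n}(\gamma)^{iy}$ converges, so $\lambda^{2iy}=1$. This holds for a bounded infinite set of $\lambda>1$, so $y=0$.

When $y=0$ we may take $u$ real. Its sets of maxima and of minima are both invariant under all maps $\gamma\mapsto\gamma\tau_w$. They are therefore at distance zero, and $u$ is constant. Thus $1$ is a simple eigenvalue of $\cL_{s_*}$, and is not in the spectrum of $\cL_{s_*+iy}$ for $y\neq0$.

\emph{Step 3: counting.} For $\operatorname{Re}s>s_*$,
$$\sum_w|H_w|^s=|\Lambda|^s\,\big((1-\cL_s)^{-1}\psi_s\big)(\gamma).$$
The spectral projection of $\cL$ at $1$ is $u\mapsto\nu(u)h$, where $\nu$ is a positive functional with $\nu(h)=1$. The derivative of the perturbed eigenvalue at $s_*$ is $\nu\big((\partial_s\cL_s)h\big)$, which is negative because $\log p_a\le\log\rho$. So the series continues analytically across the line $\operatorname{Re}s=s_*$, except for a simple pole at $s_*$ with positive residue. The Wiener--Ikehara theorem gives (ii) for every $\gamma\in\cX$. Since $\id\in\cX$, the number $s_*$ is the exponent of the quadratic family. It therefore does not depend on $\gamma_0$.

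\emph{Step 4: dimension.} For $s>s_*$ we have $\sum_{|w|=n}|W_w|^s\to0$. So the infinitely renormalizable parameters have dimension at most $s_*$.

For $1/2<s<s_*$ we have $\cL_sh\ge\rho^{s-s_*}h$. Hence there is a finite set $\cA'\subset\cA$ with $\sum_{a\in\cA'}p_a(\gamma)^sh(\gamma\tau_a)\ge h(\gamma)$ on $\cX$. Divide the mass of each $W_w$ among the $W_{wa}$, $a\in\cA'$, in proportion to the terms of this sum at $\gamma\tau_w$. We obtain a probability measure on the infinitely renormalizable parameters which gives $W_w$ mass $O(|W_w|^s)$. By (F2), the lengths of these $W_{wa}$ and of the gaps between them are comparable to $|W_w|$. The mass distribution principle shows that the dimension is at least $s$.

Finally, parts (i) and (iii) of the Reduced Main Theorem show that the non-renormalizable parameters which are neither regular nor stochastic have dimension at most $1/2$. Apply this to each $R_w\ff$. The only parameters not accounted for are the countably many points $\gamma\tau_w(1/4)$.
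\end{proof}

\noindent{\bf Notation.} From now on $\ff$ is a $K$-family with $\Lambda=[-2,0]$, and $f=f_t$. The symbols $\lesssim$, $\gtrsim$, $\asymp$ and the constants $C,c,\eta>0$ and $\kappa>1$ depend only on $K$, unless stated otherwise. A set $X$ has a \emph{collar} in a disc $Y$ if it is surrounded in $Y$ by an annulus of modulus $\gtrsim1$. In that case $\diam X\lesssim\dist(X,\partial Y)$, and $X$ has bounded hyperbolic diameter in $Y$.

\section{Ploughing: derivatives along the principal nest}\label{sec:phase}
The result of this section is Proposition~\ref{pro:der}. The construction in \S\ref{ss:nest} is Lyubich's.

\subsection{The principal nest}\label{ss:nest}
We describe it for the quadratic family. A family of quadratic-like maps $g:U\to V$ over a parameter disc $\Delta$ is \emph{full} if $g(0)$ tends to $\partial V$ as the parameter tends to $\partial\Delta$, and winds once around $0$. By the argument principle, if $x(c)$ is holomorphic and stays in a compact part of $V$, then $g(0)-x(c)$ has exactly one zero, and it is simple.

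A \emph{node} is a real symmetric full family in which $V$ is nice, meaning that the forward orbit of $\partial V$ avoids $V$, the map $g$ is the first return map to $V$, and $U\ni0$ is its central domain. The \emph{center} of the node is the parameter where $g(0)=0$. Its \emph{cusp} is the parameter where $g|U$ has a fixed point of multiplier $1$. Put
$$V^0=V,\qquad V^{m+1}=(g|U)^{-1}V^m,\qquad\Delta^N=\{c\in\Delta:g^i(0)\in U\text{ for }1\le i\le N\}.$$
The family $g:V^{N+1}\to V^N$ is full over the disc $\Delta^N$. For $c\in\Delta^N$ define $G=g^{m+1}$ on $V^m\setminus V^{m+1}$, for $0\le m\le N$. Each branch of $G^k$ maps a disc, called a \emph{cylinder of order $k$}, univalently onto $V$. The cylinders move holomorphically over $\Delta^N$.

Suppose that for some real $c$ the point $g(0)$ lies in a cylinder $\Gamma\subset V^N\setminus V^{N+1}$ of order $k\ge1$. Then
$$\hat g=G^k\circ g:\ \hat U=(g|U)^{-1}\Gamma\to V$$
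is a full family over $\hat\Delta=\{c\in\Delta^N:g(0)\in\Gamma\}$. We obtain a new node, a \emph{child of order $k$}, by setting
$$V'=V^{N+1},\qquad U'=\hat g^{-1}(V'),\qquad\Delta'=\{c\in\hat\Delta:\hat g(0)\in V'\}.$$
We call $\hat g:\hat U\to V$ the \emph{extension} of the child. The two components of $(g|U)^{-1}V'$ are return domains of the child, and are called \emph{immediate}. The level of a child is one more than the level of its parent.

\begin{pro}[Lyubich]\label{pro:nest}
There is a collection of nodes of level $1$ such that they and their descendants have the following properties, uniformly in $c\in\Delta$.
\begin{enumerate}
\item[(a)] The nodes of level $1$ split into finitely many groups, with disjoint discs $\Delta$ in each group. They cover all parameters in $[-2,0]$ to the left of the doubling window for which $0$ is recurrent or periodic. For these nodes, $V$ contains a disc of definite size about $0$, and orbits in the Julia set that avoid $V$ are uniformly expanded.
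\item[(b)] At level $j$ we have $\modu(V\setminus U)\gtrsim j$.
\item[(c)] Every branch of the first landing map to $V$ extends to a univalent map onto a disc in which $V$ has a collar. Every return domain which is not immediate has a collar in $V$.
\item[(d)] The disc $\Delta^1$ has a collar in $\Delta$. For each child, $\{c\in\hat\Delta:\hat g(0)\in U\}$ has a collar in $\hat\Delta$.
\end{enumerate}
\end{pro}

Let us explain how this is read off from the literature. Let $c_0$ lie between $-2$ and the left end of the doubling window. Then $Q_{c_0}$ has symmetric discs $0\in V\Subset\tilde V$ such that the forward images of $\partial V$ avoid $\tilde V$. If $0$ is recurrent or periodic, or more generally returns to the first piece of the principal nest, take the first two pieces of that nest. Otherwise $Q_{c_0}$ is a Misiurewicz map, and we take a small couple of large modulus~\cite{PR}. These couples persist near $c_0$, so finitely many of them suffice. The nodes of level $1$ are the parameter discs, meeting a small neighbourhood of $c_0$, on which the critical value lies in a given landing domain of $V$. They are full by~\cite[\S3]{L4} in the first case and by transversality~\cite{vS} in the second. This gives (a), and (c) at level $1$.

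Part (b) is the linear growth of moduli~\cite[Theorem III]{L1}. At higher levels, (c) follows by pulling back $V\setminus U$. By~\cite[\S4]{L4}, the annuli $V\setminus U$ move over $\Delta$ with uniformly bounded dilatation, so they and their univalent pullbacks give parameter annuli of comparable modulus. This is (d). For couples of the second kind the moduli are large from the start, and the dilatation bound follows directly by induction: a large parameter collar makes the dilatation at the next level close to $1$.

By (a), the center of every maximal window of period greater than $2$ is the center of a node. Every non-renormalizable, non-regular parameter with recurrent critical point lies in an infinite chain of nodes, each a child of the one before.

We carry all these objects over to $\ff$ by $\varphi$ and $h_c$. This changes moduli by a factor at most $K$. We write $J$, $I$, $I^m$ for the real traces of $\Delta$, $V$, $V^m$ in the family $\ff$.

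\subsection{One level}
Fix a node and a parameter $t\in J$ with $g(0)\in I^N\setminus I^{N+1}$. Put $I'=I^{N+1}$. On each return domain, $g$ is $f$ followed by a landing branch. This branch has bounded distortion by (c), and its real domain has length $\lesssim|I|^2$. Since $|Df(x)|\asymp|x|$, we get
\begin{equation}\label{eq:low}
|Dg(x)|\gtrsim|x|/|I|.
\end{equation}
If $g|U=f^n$, put $D=|Df^{n-1}(f(0))|$. Then $|Dg(x)|\asymp D|x|$ on $I^1$, and $D|I|\gtrsim1$.

Rescaling by $\pm D$ normalizes $g|U$. In the normalized coordinate, let $\zeta=g(0)$ and define
$$\omega=\begin{cases}\min\{1,\ \inf_{I^1}(g(x)-x)\}&\text{if }\zeta>0,\\ 1&\text{if }\zeta<0.\end{cases}$$
Since $0$ escapes from $U$, we have $|\zeta|\gtrsim1$ and $\omega>0$. For $x\in I$, let $P_i(x)$ be the absolute value of the derivative of the iterate of $f$ that takes $f(x)$ to $f(g^ix)$. For $x\ne0$ we have $P_i(x)\asymp|Dg^i(x)|\,|g^ix|/|x|$.

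\begin{lem}\label{lem:casc}
If $x\in I^1$ and $g(x)\notin I'$, then $D|g(x)|\gtrsim|\zeta|^{1/2}\gtrsim1$. If $y\in I^m\setminus I^{m+1}$ with $m\le N$, then
$$P_m(y)\gtrsim1\qquad\text{and}\qquad\sum_{i=0}^mP_i(y)^{-1}\lesssim\omega^{-3/2}.$$
\end{lem}

\begin{proof}
Work in the normalized coordinate and put $y_i=g^i(y)$. Then $P_i/P_{i-1}\asymp|y_i|$. Fix $R$ so large that this ratio is at least $2$ when $|y_i|\ge R$. The maps $g|U$ with bounded $\zeta$ range over a precompact set of quadratic-like maps, each of which has exactly two fixed points.

Suppose $\zeta<0$. Then $g$ has a fixed point $\beta\asymp|\zeta|^{1/2}$ with multiplier at least $1+c$, and $I'\supset[-\beta,\beta]$. This gives the first claim. The sequence $|y_i|>\beta$ increases. It makes a bounded number of steps between a small neighbourhood of $\beta$ and $R$. Hence $P_i$ grows exponentially.

Suppose $\zeta>0$. Then $g\ge\zeta$, which gives the first claim, and $\zeta\le y_1<y_2<\cdots$. On $I^1\cap[0,R]$ we have $g(x)-x\asymp\omega+(x-x_*)^2$ for some point $x_*$. The intervals $(y_i,y_{i+1})$, $i\ge1$, are disjoint and stay away from $0$. So distortion is bounded while $y_i\le R$, and $P_i\gtrsim y_{i+1}-y_i$ for such $i<m$. These terms contribute at most
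$$C\int\frac{dx}{(\omega+(x-x_*)^2)^2}\lesssim\omega^{-3/2}.$$
The step at which the orbit leaves $I^1\cap[0,R]$ has length $\gtrsim1$. So $P_i\gtrsim1$ at that moment, and afterwards $P_i$ at least doubles at each step.
\end{proof}

Together with \eqref{eq:low}, the lemma gives
\begin{equation}\label{eq:lowG}
|DG(y)|\gtrsim|y|/|I|.
\end{equation}

Let $Z=\{x\in I:\dist(x,\partial I)<\eta|I|\}$, with $\eta$ small. Then $Z\cap I^1=\emptyset$, so $G=g$ on $Z$.

\begin{lem}\label{lem:zone}
If $\eta$ is small enough, then $|Dg|\ge\kappa>1$ at the points of $Z$ where $g$ is defined.
\end{lem}

\begin{proof}
A return domain which has a collar and meets $Z$ has length $\lesssim\eta|I|$, and $g$ has bounded distortion on it. So $|Dg|\gtrsim1/\eta$ there.

On a real immediate domain, $g$ is the central branch of the parent, and the parent has $\zeta<0$. Write $I=(-b,b)$, and let $\beta<b$ be the positive fixed point of that branch. If $x\in Z$ and $g(x)\in I$, then $|x|\ge(1-2\eta)\beta$ and $g(x)\le|x|/(1-2\eta)$. For small $\eta$ this forces $|x|/\beta$ to be close to $1$. So $|Dg(x)|\ge\kappa$.
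\end{proof}

For an interval $T$, let $\varrho_T$ be the hyperbolic density of $h_c(\{|z|<5\})\setminus(\R\setminus T)$. On $T$ it is comparable to $1/\dist(\cdot,\partial T)$. The critical orbit is real, so inverse branches extend to these slit domains. If $T$ is the real trace of a cylinder of order $k$, the Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
\varrho_I(G^ky)\,|DG^k(y)|\ge\varrho_T(y)\ge\varrho_I(y),\qquad y\in T.
\end{equation}
If $y\notin Z$, then $y$ is at bounded hyperbolic distance from $0\notin T$. So $\varrho_T(y)\ge\kappa\varrho_I(y)$, after decreasing $\kappa>1$.

\begin{lem}\label{lem:exp}
If $G^k(y)\notin Z$, then $|DG^k(y)|\gtrsim e^{ck}$.
\end{lem}

\begin{proof}
Cut the orbit at its visits to $I\setminus Z$. Lemma~\ref{lem:zone} handles an initial run in $Z$. Consider a block which starts at $z\notin Z$, then makes $m\ge0$ visits to $Z$, and ends at $G^{m+1}z\notin Z$. Let $M_1\ni Gz$ and $M_0\ni z$ be the pullbacks of $I\setminus Z$ along the block. By Lemma~\ref{lem:zone} and the Koebe theorem, $|M_1|\lesssim\kappa^{-m}|I|$. By \eqref{eq:lowG}, $|M_0|^2\lesssim|M_1||I|$. So $|DG^{m+1}(z)|\gtrsim\kappa^{m/2}$.

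The block therefore expands the metric $\varrho_I$ by at least $\max\{\kappa,c\kappa^{m/2}\}\ge e^{c'(m+1)}$. Multiply over the blocks, and use $\varrho_I\asymp1/|I|$ on $I\setminus Z$.
\end{proof}

\subsection{All levels}
Let $t$ belong to a chain of nodes of levels $1,\dots,l$. We use the index $j$ for the objects of level $j$, evaluated at $t$. Let $k_j$ be the order of the node of level $j+1$.

\begin{pro}\label{pro:der}
\begin{enumerate}
\item[(a)] $D_l\ge C^{-l}\exp\big(cl^2+c(k_1+\dots+k_{l-1})\big)$.
\item[(b)] $\displaystyle\sum_{0\le i<n_l}|Df^i(f(0))|^{-1}\le C^l\prod_{j<l}\omega_j^{-3/2}$.
\item[(c)] If the chain is infinite and $|\zeta_j|\to\infty$, then $|Df^i(f(0))|\to\infty$.
\end{enumerate}
\end{pro}

\begin{proof}
We have $D_{j+1}=D_j|DG^{k_j}(g_j(0))|\gtrsim e^{ck_j}D_j$ by Lemma~\ref{lem:exp}. We also have $D_l\gtrsim1/|I_l|\gtrsim e^{cl^2}$ by Proposition~\ref{pro:nest}(b). The geometric mean of these two bounds gives (a).

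For (b), let $\sigma_j$ be the supremum of $\sum_{0\le i<n(x)}|Df^i(f(x))|^{-1}$ over the points $x\in I_j$ which return to $I_j$, where $n(x)$ is the return time. Then $\sigma_1\lesssim1$. We show that $\sigma_{j+1}\lesssim\omega_j^{-3/2}\sigma_j$. Drop the index $j$, and let $x\in I'$ return to $I'$ after $q$ iterates of $g$. By the chain rule it is enough to prove
\begin{equation}\label{eq:goal}
\sum_{0\le i<q}P_i(x)^{-1}\lesssim\omega^{-3/2}.
\end{equation}
We may assume $q>1$. Put $y_r=G^r(g(x))$, for the values of $r\ge0$ before the return. Let $B_r$ be the value of $P_i(x)$ at the time when $g^i(x)=y_r$. Thus
$$B_r\asymp D\,|y_r|\,|DG^r(y_0)|.$$
By Lemma~\ref{lem:casc}, $B_0\gtrsim|\zeta|^{1/2}$, and \eqref{eq:goal} will follow from $\sum_r1/B_r\lesssim1$.

Let $T\subset I^N$ be the domain of the branch of $G$ at $y_0$. The closure of $g(I')$ contains $y_0$ and an endpoint of $I^N$. Hence $\dist(y_0,\partial T)\le|g(I')|\lesssim D|I'|^2$. Suppose that $y_r$ is the $\nu$-th of the points $y_1,y_2,\dots$ to lie outside $Z$. By \eqref{eq:schwarz} and the remark after it,
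$$B_r\gtrsim D\,|y_r|\,\frac{\kappa^\nu|I|}{\dist(y_0,\partial T)}\gtrsim\kappa^\nu\frac{|I|}{|I'|}.$$
If $y_r\in Z$ and $r\ge1$, then $B_r\gtrsim B_{r-1}$ by \eqref{eq:lowG}. Along a run in $Z$ we have $B_{r+m}\gtrsim\kappa^mB_r$ by Lemma~\ref{lem:zone}. So each run contributes to $\sum1/B_r$ at most a constant times the term before it, or $O(1/B_0)$ if it is an initial run. This proves (b).

For (c), suppose $|\zeta|$ is large. Then all ratios $P_i/P_{i-1}$ in Lemma~\ref{lem:casc} exceed $1$. So the estimates above give
$$P_i(x)\ge M_j:=c\min\{|\zeta_j|^{1/2},\,|I_j|/|I_{j+1}|\}\qquad\text{for }1\le i<q,$$
and $M_j\to\infty$. Let $m_j\ge1/\sigma_j$ be the infimum of the derivatives that appear in the definition of $\sigma_j$. Then $m_{j+1}\ge m_j$ for large $j$. For $n_j\le i<n_{j+1}$ we have $|Df^i(f(0))|\ge M_jm_j$, which tends to infinity.
\end{proof}

\section{Harvest: lengths of the windows}\label{sec:par}
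We shall construct univalent functions of the parameter, so that the Koebe theorem can replace quasisymmetric estimates.

We start with the familiar formula for the length of a window~\cite{YGOT}. Let $0$ have period $n$ at the center of $H_w$. At that parameter put $D=|Df^{n-1}(f(0))|$ and $E=|\partial_tf_t^n(0)|$. The derivative of the multiplier with respect to $t$ has modulus $2DE$ there. By (F2), the multiplier is univalent and bounded on a disc of radius $\asymp|\Lambda_w|$ about the center, and its image contains a disc of definite size. Hence
\begin{equation}\label{eq:size}
|\Lambda_w|\asymp\frac1{DE}.
\end{equation}

\subsection{Univalent functions of the parameter}
Call a point \emph{marked} if it is an image or a preimage of $0$, a periodic point, or a preimage of an endpoint of one of the intervals $I$. If a marked point $z(c)$ of $Q_c$ is holomorphic in $c$, then $h_c(z(c))$ is holomorphic in $t=\varphi(c)$. Indeed, it is continuous, and it either satisfies the same dynamical equation or lands on a hyperbolic set.

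\begin{lem}\label{lem:transfer}
Let $F=(z_1-z_0)/(z_2-z_0)$, where the $z_i$ are marked points of $Q_c$. Suppose that $F$ maps a disc $B\subset\{|c|<5\}$ univalently onto $\{|z|<\eta\}$, and vanishes at a point of $[-2,0]$. Then the corresponding function for $\ff$ maps a subdisc of $\varphi(B)$ univalently onto $\{|z|<\eta'\}$, where $\eta'$ depends only on $\eta$ and $K$. The same holds for $F=(z_1-z_2)^2/(z_1z_2)$, where $\{z_1,z_2\}$ is an unordered pair.
\end{lem}

\begin{proof}
By the Schwarz lemma we may decrease $\eta$ so that $\overline B\subset O_K$. The maps $h_c$ are uniformly quasisymmetric, so the new function has modulus at least $\eta'$ on $\varphi(\partial B)$. Contracting $B$ to a point in the subscript of $h_c$ shows that its winding number there is that of $F$, which is one.
\end{proof}

\begin{lem}\label{lem:cusp}
Let $t^\circ\in J$ be the cusp of a node. Then $\omega(t)\gtrsim|t-t^\circ|/|J|$ for all $t\in J$ at which $\omega$ is defined. Moreover $|W_a|\lesssim|\Lambda_a|$ for all $a\in\cA$.
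\end{lem}

\begin{proof}
Work first in the quadratic family. Let $\alpha,\beta$ be the fixed points of $g|U$, and let $F=(\alpha-\beta)^2/(\alpha\beta)$. If $|F|$ is small, both multipliers are close to $1$. If $g(0)\notin U$, the two inverse branches of $g$ on $U$ have images of bounded hyperbolic diameter in $U$, so both multipliers have modulus at least $1+c$. Hence $\{|F|<\eta\}\subset\Delta^1$ for small $\eta$.

A full family is a homeomorphic copy of the quadratic family~\cite{DH}, so $F$ has a single simple zero, at the cusp. Thus $F$ is univalent on $\{|F|<\eta\}$. By Lemma~\ref{lem:transfer} the same holds for $\ff$. If $\omega(t)$ is small, then $\omega(t)\asymp|F(t)|$. The first claim now follows from the Koebe theorem.

For the second claim we may work in the quadratic family and ignore the doubling window. Use the node with the same center as $W_a$. Let $\lambda$ be the multiplier on $H_a$. Near the cusp we have $|F|\asymp(1-\lambda)^2$. So for a small fixed $\delta$, the intervals $\{1-\delta<\lambda<1\}$ and $\{1-2\delta<\lambda<1-\delta\}$ have comparable lengths. The inverse of $\lambda$ is univalent on the unit disc, so $\{0<\lambda<1-\delta\}$ has length $\lesssim1/(DE)$. Now use \eqref{eq:size}.
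\end{proof}

Fix a node and one of its children, with data $N,\Gamma,k$ and center $c_0$. Put $p=g^{N+1}(0)$ and $Y=g^N(\Gamma)$. Then $Y\subset V\setminus U$ is a cylinder of order $k$. Let $x_0\in Y$ be the point with $G^k(x_0)=0$. Let $x_1$ be the endpoint of $Y\cap\R$ which is nearer to $x_0$ at $c_0$, and let $\pm b$ be the endpoints of $V\cap\R$. Continue these points holomorphically, and define
$$F=\frac{p-x_0}{x_1-x_0}.$$

\begin{lem}\label{lem:key}
The function $F$ maps a real symmetric disc $B\ni c_0$ univalently onto $\{|z|<\eta\}$. This disc does not contain the cusp of the node, and the endpoints $\pm b'$ of $V'\cap\R$ continue holomorphically over $B$ as points of $V\setminus\{0\}$.
\end{lem}

\begin{proof}
We choose a full family $g:U_*\to V_*$ over a disc $\Omega$ as follows. If at least one of the $k$ branches of $G$ that define $Y$ is not immediate, take the node itself. If all are immediate, take the extension of the node. The second choice is needed because $V$ may be very thin. Define $\Omega^N$ in the same way as $\Delta^N$.

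In both cases $U_*$ has a collar in $V_*$, and $\Omega^1$ has a collar in $\Omega$, by Proposition~\ref{pro:nest}. Also $Y$ moves holomorphically over $\Omega^N$, is disjoint from $U_*$, and has a collar in $V_*$. In the first case this collar is pulled back from the collar of a non-immediate branch. In the second case the immediate domains persist over all of $\Omega$, are disjoint from $U_*$, and lie in the central domain of the parent. Therefore
\begin{equation}\label{eq:k1}
|x_1-x_0|\lesssim\dist(x_0,\partial V_*)\qquad\text{on }\Omega^N.
\end{equation}
If $N\ge1$, we also have
\begin{equation}\label{eq:k2}
|x_1-x_0|\lesssim|x_0|\qquad\text{on }\Omega^N.
\end{equation}
To see this, suppose first that one of the $k$ branches has its domain in $U$. It is not the first branch, so $Y$ has a collar in the domain of the first branch, which omits $0$. If there is no such branch, then $(x_1-x_0)/x_0$ is holomorphic on all of $\Omega$, omits $0$ and $-1$, and has modulus at most $1$ at $c_0$. By Schottky's theorem it is bounded on $\Omega^1$.

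Let $B$ be the component of $\{|F|<\eta\}\subset\Omega^N$ that contains $c_0$. The point $p$ tends to $\partial V_*$ at $\partial\Omega^N$. So by \eqref{eq:k1}, $F$ maps $B$ properly onto $\{|z|<\eta\}$ when $\eta$ is small. For $c\in B$, let $S$ be the round disc with center $x_0$ and radius $\eta|x_1-x_0|$. It contains $p$.

We claim that $S$ contains none of the points $g^i(0)$, $1\le i\le N$. Otherwise $S$ meets $U_*$. By \eqref{eq:k1}, some hyperbolic disc $\Theta\subset V_*$ of bounded radius then contains $U_*$ and $p$. The set $g^{-1}\Theta$ contains $0$ and these points $g^i(0)$, and it has a collar in $U_*$. Since $x_0\notin U_*$, this gives $|g^i(0)-x_0|\gtrsim|x_0|$. For small $\eta$ this contradicts \eqref{eq:k2}.

So the branch of $g^{-N}$ that takes $p$ to $g(0)$ is defined on $S$, continuously in $c\in B$. Its value at $x_0$ is one of the branches of $g^{-N}(x_0)$. Each of these is holomorphic on $\Omega^N$, because $x_0\notin U_*$. The zeros of $F$ in $B$ are the parameters where $g(0)$ equals this branch. By fullness there is only one, and it is simple. Hence $F$ is univalent on $B$.

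For $z=0,b,-b$, the function $(z-x_0)/(x_1-x_0)$ omits $0$ and $1$ on $B$, and has modulus at least $1$ at $c_0$. By Schottky's theorem it is $\gtrsim1$ where $|F|<\eta/2$. After decreasing $\eta$, we therefore have $p\neq\pm b$ on $B$. The earlier points $g^i(0)$ lie in $U_*\subset V$, so they also differ from $\pm b$. Hence the preimages $\pm b'$ continue over $B$.

At the cusp, $p$ lies in $(g|U)^{-1}U$, which has a collar in $U$. So $|p-x_0|\gtrsim|x_0|$ there. Decreasing $\eta$ once more excludes the cusp from $B$.
\end{proof}

\subsection{Territories}
We return to the family $\ff$. Let $J'$ be the real parameter interval of the child.

\begin{pro}\label{pro:terr}
Each child has an interval $\Pi$, with $J'\subset\Pi\subset J$, such that the following hold.
\begin{enumerate}
\item[(a)] Children of the same node and of the same order have disjoint intervals $\Pi$.
\item[(b)] $\dist(t^\circ,\Pi)\gtrsim|\Pi|$.
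\item[(c)] At the center of the child, $|\partial_t\hat g(0)|\gtrsim|I|/|\Pi|$.
\item[(d)] At every $t\in J'$, we have $|J'|/|I'|\lesssim|\Pi|/|I|$.
\end{enumerate}
\end{pro}

\begin{proof}
By Lemma~\ref{lem:transfer}, Lemma~\ref{lem:key} holds for $\ff$. Let $t_0$ be the center of the child. Let $\Pi_0=(F|B)^{-1}[0,\eta/2]$ and $r=|\Pi_0|$, and put $\Pi=\Pi_0\cup J'$. By the Koebe theorem, $|F(t)|\asymp|t-t_0|/r$ on the part of $B$ where $|F|\le\eta/2$.

On $\Pi_0$ the point $p$ lies between $x_0$ and $x_1$. Pulling back, we see that $g(0)\in\Gamma$ on all of $\Pi$. A parameter determines $N$ and the cylinder of order $k$ that contains $g(0)$. This gives (a). The cusp lies neither in $B$ nor in $\hat\Delta$, and $\Delta'$ has a collar in $\hat\Delta$. This gives (b).

By \eqref{eq:schwarz}, at the parameters in $J'$,
\begin{equation}\label{eq:scale}
|DG^k(x_0)|\,|x_1-x_0|\gtrsim|I|.
\end{equation}
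At $t_0$ we have $\partial_t\hat g(0)=DG^k(x_0)(x_1-x_0)F'(t_0)$. This gives (c).

Part (d) is trivial unless $|I'|/|I|$ is small at $t$. The ratio $b'/b$ is holomorphic on $\hat\Delta$ and omits $0$ and $1$. So we may assume that it is small on all of $J'$. Let $e_\pm\in Y$ be the preimages of $\pm b'$ under $G^k$, and put $\ell=(e_+-e_-)/(x_1-x_0)$. On $J'$, both $p$ and $x_0$ lie between $e_-$ and $e_+$. By the Koebe theorem and \eqref{eq:scale},
$$|F|\le|\ell|\lesssim|I'|/|I|\qquad\text{on }J'.$$
Hence $J'$ lies in the part of $B$ where $|F|\le\eta/2$, and $|t-t_0|\lesssim r|\ell(t)|$ on $J'$.

The functions $(e_\pm-x_0)/(x_1-x_0)$ omit $0$ and $1$ on $B$, and are small at $t_0$. So $\ell$ is bounded where $|F|\le3\eta/4$. It has no zeros. By Harnack's inequality, for $t\in J'$,
$$\Big|\log\frac{|\ell(t)|}{|\ell(t_0)|}\Big|\lesssim\frac{|t-t_0|}r\log\frac C{|\ell(t)|}\lesssim|\ell(t)|\log\frac C{|\ell(t)|}\lesssim1.$$
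Thus $|\ell|$ is constant on $J'$ up to a bounded factor. So $|J'|\lesssim r|\ell(t)|\lesssim|\Pi||I'|/|I|$ at every $t\in J'$.
\end{proof}

\subsection{Proof of the Reduced Main Theorem}
\begin{proof}[Proof of (i)]
The first assertion is in Lemma~\ref{lem:cusp}. For the second, it suffices to bound the sum of $|\Lambda_w|^s$ over all nodes, where $H_w$ is the periodic window with the same center as the node.

Consider a node of level $l$ and its chain of ancestors, and evaluate everything at its center. Let $\Pi_j\subset J_j$ be the territory of the node of level $j+1$. Apply Proposition~\ref{pro:terr}(c) at the last step and (d) at the earlier ones. Since $|I_1|\gtrsim1$, we obtain
\begin{equation}\label{eq:E}
\frac1E\le C^l|J_1|\prod_{j<l}\frac{|\Pi_j|}{|J_j|}.
\end{equation}
This also holds for $l=1$. In that case $|g(0)/b|\gtrsim1$ near $\partial\Delta$, so $g(0)/b$ is univalent over a disc of definite size, and Lemma~\ref{lem:transfer} applies.

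By the chain rule and Proposition~\ref{pro:der}(b),
$$\frac ED=\Big|\sum_{0\le i<n_l}\frac{(\partial_tf)(f^i(0))}{Df^i(f(0))}\Big|\le C^l\prod_{j<l}\omega_j^{-3/2}.$$
Write \eqref{eq:size} as $|\Lambda_w|\asymp(E/D)E^{-2}$. By \eqref{eq:E}, Lemma~\ref{lem:cusp} and Proposition~\ref{pro:terr}(b),
\begin{equation}\label{eq:half}
|\Lambda_w|^{1/2}\le C^l|J_1|\prod_{j<l}m(\Pi_j),\qquad m(\Pi_j):=|J_j|^{-1/4}\int_{\Pi_j}|t-t_j^\circ|^{-3/4}\,dt.
\end{equation}
By Proposition~\ref{pro:terr}(a), the weights $m(\Pi)$ of the children of a given node and a given order add up to at most $8$.

On the other hand, $1/E\le C^l$ by \eqref{eq:E}. So \eqref{eq:size} and Proposition~\ref{pro:der}(a) give
\begin{equation}\label{eq:small}
|\Lambda_w|\le C^l\exp\big(-cl^2-c(k_1+\dots+k_{l-1})\big).
\end{equation}
Let $s=1/2+\delta$. Multiply \eqref{eq:half} by the $\delta$-th power of \eqref{eq:small}, and sum over the nodes of level $l$, one generation at a time. The lengths $|J_1|$ have bounded sum by Proposition~\ref{pro:nest}(a). The result is at most
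$$C(s)^l\,e^{-c\delta l^2}\Big(8\sum_{k\ge1}e^{-c\delta k}\Big)^{l-1},$$
which is summable over $l$.
\end{proof}

\begin{proof}[Proof of (ii)]
Here constants may depend on the family. We use the parameter exclusion of Gao and Shen, with the numbering of the arXiv version of~\cite{GaS}. Take an interior parameter $t_0\notin\bigcup W_a$ at which $0$ lands on the repelling fixed point $\alpha$. It satisfies their summability condition, and by transversality also their non-degeneracy condition.

For $t$ near $t_0$, let $S_1<S_2<\cdots$ be the times at which $f(0)$ enters their neighbourhood of $0$ of size $\asymp\sqrt\eps$. Let $d_k\ge0$ be the depth of the $k$-th entry, so that $|f^{S_k+1}(0)|\asymp e^{-d_k}\sqrt\eps$. Put
$$A(n)=\sum_{0\le i<n}\frac{|Df^i(f(0))|}{|f^{i+1}(0)|},\qquad L_k=|Df^{S_k}(f(0))|.$$
Let $X$ be the set of $t$ such that $d_1+\dots+d_k\le C_0k$ for all $k$. We need the following results of theirs.
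\begin{itemize}
\item Given $\eta>0$, if $C_0$ is large and then $\eps$ is small, the set $X'=X\cap[t_0-\eta\eps,t_0+\eta\eps]$ has positive measure (Reduced Main Theorem).
\item We have $L_{k+1}\ge Me^{-2d_k}L_k$, where $M\to\infty$ as $\eps\to0$. On $X'$ we have $|Df^{S_k+1}(f(0))|\ge(Me^{-2C_0})^k$ (Proposition 2.1 and Lemma 2.1).
\item We have $A(S_k)\le C(\eps)\big(L_k+\sum_{j<k}e^{d_j}L_j\big)$ (Lemma 3.4).
\item For $t\in X'$ and large $n$, consider the parameter interval of radius $c/A(n)$ about $t$. On it, $|\partial_tf^{n+1}(0)|$ and $|Df^n(f(0))|$ are both comparable to the value of the latter at $t$ (Corollary 3.1 and Proposition 4.1).
\end{itemize}

First, no $t\in X'$ is renormalizable if $\eta$ and $\eps$ are small. Indeed, let $T\ni0$ be the periodic interval of a first renormalization, of period $n$. This period is large, since $t_0\notin\bigcup W_a$. Before time $n$, the critical orbit follows $\alpha$ until its derivative is $\asymp1/|t-t_0|$. By bounded distortion on $f(T)$, we get $|T|^2\lesssim|t-t_0|\le\eta\eps$. So $n-1$ is one of the $S_k$, and $|Df^n(f(0))|$ is large. But this number is bounded, by (F2).

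Fix $t\in X'$, and allow constants to depend on $t$ and $\eps$. We claim that $A(n)\lesssim|Df^n(f(0))|$ for infinitely many $n$. If there are only finitely many entries, this holds for all large $n$, by uniform expansion away from $0$. Otherwise, we may assume $M\ge4e^{3C_0}$. Then $k\log(M/2)-3\sum_{j<k}d_j$ tends to infinity. Whenever it reaches a new maximum, we have $L_k\ge2^{k-j}e^{d_j}L_j$ for all $j<k$. So $A(S_k)\lesssim L_k$, which proves the claim.

For such $n$ put $L=|Df^n(f(0))|$. A parameter interval of radius $\asymp1/L$ about $t$ is mapped by $t'\mapsto f_{t'}^{n+1}(0)$ onto an interval of definite length. The preimages of $0$ under $f_t$ are dense. So this parameter interval contains the center of a periodic window $H_w$ of period $n+O(1)$, at which $DE\lesssim L^2$. By \eqref{eq:size}, the maximal window $W_a\supset H_w$ satisfies $\dist(t,W_a)\lesssim|W_a|^{1/2}$.

Since $t\notin\bigcup W_a$, infinitely many different $a$ occur in this way. As $X'$ has positive measure, the Borel--Cantelli lemma gives $\sum|W_a|^{1/2}=\infty$.
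\end{proof}

\begin{proof}[Proof of (iii)]
All periodic points of $f_t$ are repelling. If $|Df^i(f(0))|\to\infty$, then $f_t$ is stochastic by~\cite{BRSS}. This covers the case where $0$ is not recurrent. So $t$ lies in an infinite chain of nodes, and by Proposition~\ref{pro:der}(c) there is $M$ such that $|\zeta_j(t)|\le M$ for infinitely many $j$.

For large $j$ the disc $\Delta_j$ lies in $O_K$, by Proposition~\ref{pro:nest}(d). The function $\zeta_j$ is holomorphic on $\varphi(\Delta_j)$. It has a single simple zero, at the center $t_j$, where $|\zeta_j'|=DE$. By Proposition~\ref{pro:nest}(b), the normalized range $V_j$ contains a disc about $0$ whose radius tends to infinity with $j$. So for large $j$ we have $|\zeta_j|>2M$ near the boundary of $\varphi(\Delta_j)$, and $\zeta_j$ is univalent on $\{|\zeta_j|<2M\}$.

By the Koebe theorem and \eqref{eq:size}, $|t-t_j|\lesssim M/(DE)\lesssim M|W_a|$, where $W_a$ is the maximal window that contains $t_j$. Since $t_j\to t\notin\bigcup W_a$, infinitely many different $a$ occur.
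\end{proof}

\end{document}
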